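# Connections with algebraic monodromy: a criterion at infinity and modulo $p$

Claude

*Autonomous unpublished manuscript*

2020 MSC numbers: 14D20, 34M50, 34M55, 32U40

**Abstract.** We prove that a $k$-dimensional algebraic family of connections on a curve, of any rank, has an algebraic image in the character variety if and only if the spectra of its $p$-curvatures depend on $k/2$ parameters. Consequently this property is preserved by automorphisms of $\mathbb C$ and by deformations, and every regular map between moduli spaces of connections is polynomial in the monodromy.

## 1 Introduction

The sixth Painlevé equation governs the isomonodromic deformations of the rank two system
$$\frac{dy}{dz}=\Big(\frac{A_0}{z}+\frac{A_1}{z-1}+\frac{A_t}{z-t}\Big)y. \tag{1}$$
The traces of the monodromy matrices are its first integrals. They are transcendental functions of the initial conditions, and yet they map the space of initial conditions onto an algebraic surface. *Our aim is to decide, in every rank and genus, which algebraic families of connections have an algebraic set of monodromies.*

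Let $X$ be a smooth complex projective curve, $D\subset X$ a finite set, possibly empty, and $n\ge1$. At each point of $D$ we fix $n$ exponents, the sum of all exponents being an integer. If $D\neq\emptyset$ we take them generic: two exponents at the same point never differ by an integer, and a choice of $m$ exponents at each point, $0<m<n$, never has an integer sum.

Let $M_{dR}$ be the moduli space of rank $n$ connections with simple poles on $D$ and these residual eigenvalues. Let $M_B$ be the affine variety of semisimple representations of $\pi_1(X\setminus D)$ with the corresponding local eigenvalues. Monodromy defines a biholomorphism [11, 28]
$$RH:M_{dR}\to M_B .$$
We allow $X$ to be disconnected, with independent data on the components, so that products of moduli spaces are included. Subvarieties are closed and irreducible. A subvariety $Z\subset M_{dR}$ is *bi-algebraic* if $RH(Z)$ is algebraic.

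Two purely algebraic constructions can be applied to $Z$. First, multiply its connections by a parameter $\hbar$ and let $\hbar\to0$. The limits form a variety $Z_0$ of Higgs bundles, on which the characteristic polynomial defines the Hitchin map $h$. Second, define all the data over a finitely generated ring $\mathcal A\subset\mathbb C$ and reduce them at a closed point of $\operatorname{Spec}\mathcal A$. "Almost all reductions" refers to the closed points of a dense open subset. The main result is

**Theorem 1.** *For a subvariety $Z\subset M_{dR}$ of dimension $k$, the following are equivalent.*

*(a) $Z$ is bi-algebraic.*

*(b) $\dim h(Z_0)=k/2$.*

*(c) For almost all reductions of $Z$, the characteristic polynomials of the $p$-curvatures form a variety of dimension $k/2$.*

*(d) For almost all reductions of $Z$, the ring of regular functions has Krull dimension $k/2$.*

*In all other cases the dimensions in (b), (c), (d) are greater than $k/2$.*

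Condition (d) involves only the abstract algebraic variety $Z$. This has strong consequences.

**Theorem 2.** *Let $Z\subset M_{dR}$ be bi-algebraic.*

*(i) The conjugate of $Z$ by any automorphism of $\mathbb C$ is bi-algebraic, in the moduli space of the conjugate curve and exponents.*

*(ii) If $Z$ is a fibre of a flat algebraic family of subvarieties $Z_t\subset M_{dR}(X_t,D_t)$, with connected base and fixed exponents, then every $Z_t$ is bi-algebraic.*

*(iii) If $f$ is a regular map from $Z$ to any moduli space $M'_{dR}$ as above, then $RH\circ f\circ RH^{-1}:RH(Z)\to M'_B$ is regular.*

Both theorems extend to flat bundles on a smooth projective variety of any dimension, with (b) and (c) read on a general complete intersection curve. Indeed, restriction to such a curve is a closed embedding of both moduli spaces.

Our starting point is the paper [2] of Ben Hamed, Gavrilov and Klughertz, who looked for first integrals of Painlevé VI near the Okamoto divisor at infinity. They proved that the holonomy there is virtually commutative, and computed its first jets from the periods of the curve $y^2=z(z-1)(z-t)$. For (1), the space $M_{dR}$ is the Okamoto surface [12], and this elliptic curve is the general fibre of $h$. Theorem 1 says that such a compact fibre at infinity, of half the dimension, is exactly what makes the monodromy algebraic. By Theorem 2(iii), any regular map between two Okamoto surfaces with generic parameters is polynomial in the traces. Integrals of Painlevé VI in characteristic $p$, of the kind counted in (c), are constructed in [13].

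The study of bi-algebraic subvarieties goes back to Simpson [26, 27]. He proved that in rank one they are translates of subgroups of a special kind. Other proofs that they are cosets are due to Oswal [22] and to Pila and Tsimerman [23]. All three use the group structure, and we know of no earlier criterion in higher rank. There the stability in (i) is built into the definition of *absolute* subsets [1, 5, 27]; Theorem 2 shows that over $\mathbb C$ it is automatic. Statements (i) and (ii) are non-abelian analogues of the absoluteness of Hodge cycles and of Deligne's Principle B [7]. Condition (c) is in the spirit of the $p$-curvature conjecture [14] and of [3], but it says nothing about a single connection. We do not classify bi-algebraic subvarieties, and we do not prove that they are algebraic in the Higgs structure, as they are in rank one.

The heart of the proof is the multiplicity estimate of Proposition 3. It combines the first two terms of the Voros symbols [31] with the Chern–Levine–Nirenberg inequality [6], and yields algebraicity by Siegel's counting argument [25]. Related phenomena near an elliptic curve in a surface are studied in [8, 19, 30]. The norms in section 3 are a version of the harmonic maps to buildings of Katzarkov, Noll, Pandit and Simpson [15]. We also use ideas of Gromov–Schoen [10] and Morgan–Shalen [20].

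Section 2 describes the degeneration of $Z$ to $Z_0$. Section 3 recovers the limiting Higgs field from the growth of the monodromy. The equivalence of (a) and (b) is proved in section 4, and the remaining statements in section 5.

## 2 The degeneration to Higgs bundles

An $\hbar$-connection satisfies $\nabla(fe)=\hbar\,e\otimes df+f\nabla e$. We require simple poles on $D$, residual eigenvalues equal to $\hbar$ times the exponents, and the same degree as in $M_{dR}$. In a local frame the horizontal sections solve $\hbar y'=A(z)y$. For $\hbar=0$ we get a Higgs field $A\,dz$ with nilpotent residues. We use the following facts [18, 21, 28, 29].

- Semistable $\hbar$-connections have a quasi-projective moduli space $\mathcal M$. It is the good quotient by $GL_n$ of a fine moduli space $\mathcal R$ of objects framed at a point.
- Multiplication of $\nabla$ by constants is a $\mathbb C^*$-action which identifies the fibres $\hbar\neq0$ with $M_{dR}$. For $p\in M_{dR}$, the limit of $\hbar\cdot p$ as $\hbar\to0$ exists in $\mathcal M$.
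- On the fibre $\hbar=0$, the Hitchin map $h$ is a proper map to a vector space.

Fix $Z$ of dimension $k$. Let $\hat Z$ be the closure of $\mathbb C^*\cdot Z$, and put
$$Z_0=\hat Z\cap\{\hbar=0\},\qquad b=\dim h(Z_0).$$
The set $Z_0$ is non-empty and $\mathbb C^*$-invariant.

**Lemma 1.** *There are a smooth quasi-projective variety $S$ of pure dimension $k+1$, a function $\tau$ on $S$, and a family of $\hbar$-connections parametrized by $S$, with $\hbar=\tau^N$, having the following properties near $\tau=0$. The induced map $S\to\hat Z$ is proper, dominant on each component, and maps each fibre $S_\tau$ onto the corresponding fibre of $\hat Z$. The fibre $S_\tau$ is smooth for $\tau\ne0$, and $S_0$ is a reduced divisor with normal crossings.*

**Proof.** Let $GL_n$ act on $\mathcal R\times(\mathbb C^n)^n$, the space of framed objects with $n$ vectors in the marked fibre. Scalars act trivially on $\mathcal R$ and with weight one on the vectors. Hence the quotient $\mathcal H$ linearized by the determinant is projective over $\mathcal M$.

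By the Hilbert–Mumford criterion in King's form [17], a point is semistable exactly when the vectors lie in no proper subobject of the same slope. The action on such points is free, so the universal family descends to $\mathcal H$. The map $\mathcal H\to\mathcal M$ is onto, since the vectors may be a basis. Now choose a subvariety of $\mathcal H$ which is generically finite and surjective over $\hat Z$, resolve its singularities, and apply the semistable reduction theorem [16]. $\Box$

The eigenvalues of a Higgs field become holomorphic one-forms $\eta_1,\dots,\eta_n$ on a finite ramified covering $Y\to X$. This holds also over $D$, where they have the form $f\,dz/z$ with $f$ vanishing at $z=0$. We call them the *eigenforms*.

**Lemma 2.** *There is an open subset $B$ of $h(Z_0)$, biholomorphic to a ball in $\mathbb C^b$, with the following properties.*

*(i) On each connected component of $h^{-1}(B)\subset S_0$, every holomorphic function is a pull-back from $B$.*

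*(ii) There are periods $\Pi=(\Pi_1,\dots,\Pi_{2b})$ of the eigenforms, holomorphic on $B$, such that $\operatorname{Re}\Pi$ is a diffeomorphism onto an open subset of $\mathbb R^{2b}$.*

**Proof.** Take a small ball around a general point of a $b$-dimensional component. The Stein factorization of $S_0\to h(Z_0)$ is reduced, hence étale over that point. This gives (i).

Over $B$ the curves $Y$ form a smooth family, and $\eta_i=y_i\,dz$ is a holomorphic form on its total space. Let $v$ be a tangent vector to $B$. Contract $d\eta_i$ with local lifts of $v$ and restrict to the fibre. The result does not depend on the lifts. It is a holomorphic form on $Y$, equal to $(\partial_vy_i)\,dz$ away from the ramification, and its periods are the derivatives of those of $\eta_i$.

A holomorphic form with imaginary periods is zero. So if the real parts of all periods are stationary along $v$, then all $\partial_vy_i$ vanish, and $v=0$. The real periods therefore define an immersion. Choose $2b$ of them and shrink $B$. $\Box$

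## 3 Degenerating connections and their periods

Let $s_j\in S\setminus S_0$ converge to a point of $S_0$. Put $\varepsilon_j=|\hbar(s_j)|$, and assume that $\hbar(s_j)/\varepsilon_j$ converges. The horizontal sections solve
$$\varepsilon_jy'=A_j(z)y,\qquad A_j\to A, \tag{2}$$
where $A\,dz$ is the limiting Higgs field times a constant of modulus one. In this section the $\eta_i$ are the eigenforms of $A\,dz$, and we work on one component of $X$. Remove from $X$ the points of $D$, the branch points of $Y$, and the points where two different eigenforms agree. Call the result $X^\circ$, and put $\pi=\pi_1(X^\circ)$.

Fix a non-principal ultrafilter. For a sequence $c=(c_j)$ of complex numbers put $|c|=\lim|c_j|^{\varepsilon_j}$. The sequences with $|c|<\infty$, modulo those with $|c|=0$, form Robinson's non-archimedean field $K$. It contains $\mathbb C$ with the trivial absolute value. It is algebraically closed (take roots term by term) and spherically complete (by a diagonal argument). By Grönwall's lemma the monodromy matrices of (2) and their inverses are $e^{O(1/\varepsilon_j)}$. They define a representation $\rho:\pi\to GL_n(K)$.

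### 3.1 Split families of norms

Consider a representation of $\pi$ over a subfield of $K$, and an equivariant family of ultrametric norms $\|\cdot\|_z$ on its space, indexed by the universal covering of $X^\circ$. We call the family *split* if near each point there is a basis $e_1,\dots,e_n$ with
$$\Big\|\sum c_ae_a\Big\|_z=\max_a|c_a|\,e^{\varphi_a(z)}, \tag{3}$$
where each $\varphi_a$ is the real part of a primitive of a holomorphic form on a finite covering of $X$. These $n$ forms are the *sheets* of the family.

Suppose that $e'_a=\sum t_{ab}e_b$ is a second such basis. Then $|t_{ab}|\le e^{\varphi'_a-\varphi_b}$, and similarly for the inverse matrix. Hence $\log|\det t|=\sum\varphi'_a-\sum\varphi_a$. Some term of the determinant is at least as large as the determinant. So for some permutation $\nu$,
$$\varphi'_a=\varphi_{\nu(a)}+\log|t_{a\nu(a)}|. \tag{4}$$
Thus the sheets are well defined. The same inequalities show that (3) defines norms on the exterior powers, and after extension of scalars, independently of the basis.

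**Lemma 3.** *The representation $\rho$ has a split family with sheets $\eta_1,\dots,\eta_n$.*

**Proof.** A vector $v\in K^n$ is represented by a sequence of horizontal sections $y_j$. Put $\|v\|_z=\lim\|y_j(z)\|^{\varepsilon_j}$. This family is equivariant. To split it near $z=0$ we use the classical block diagonalization [32].

After a change of frame, $A$ is block diagonal, and the $a$-th block has a single eigenvalue $\alpha_a(z)$. Let $A_*$ be the diagonal matrix of the $\alpha_a(0)$. Choose a direction along which $\operatorname{Re}\big((\alpha_a-\alpha_b)(0)\,dz\big)\ne0$ for $a\neq b$. Work in a thin rhombus centred at $0$, with its long diagonal in this direction. After a constant conjugation and a homothety of the rhombus, $R_j=A_j-A_*$ is as small as we wish for large $j$.

Write $[\ ]_d$ and $[\ ]_o$ for the block diagonal and off-diagonal parts. The substitution $y=(I+H)u$, with $H$ off-diagonal, makes (2) block diagonal if
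$$\varepsilon_jH'=A_*H-HA_*+[R_j(I+H)]_o-H[R_j(I+H)]_d .$$
Integrate the $(a,b)$ block by variation of constants, along segments from the acute vertex for which $\operatorname{Re}\big((\alpha_a-\alpha_b)(0)\,dz\big)<0$. The resulting linear integral operator is bounded independently of $j$ and of the size of the rhombus. The contraction principle gives a solution with $\|H\|\le C\|[R_j]_o\|\to0$. Hence the new coefficient matrix still tends to $A$.

In the $a$-th block, factor out $\exp(\varepsilon_j^{-1}\int_0^z\alpha_a)$. The remaining coefficient tends to a nilpotent matrix function. Near each point, a constant conjugation makes this arbitrarily small. So the remaining transport matrices and their inverses are $e^{o(1/\varepsilon_j)}$. The solutions for which the $u(0)$ are the coordinate vectors therefore satisfy (3). $\Box$

**Lemma 4.** *Let $G$ be subharmonic on the universal covering of $X^\circ$, with $G\circ\gamma-G$ constant for each $\gamma\in\pi$. Assume that $dG$ is square integrable on $X^\circ$. Then $G$ is harmonic. If $G$ is $\pi$-invariant, it is constant.*

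**Proof.** There are compactly supported functions $\chi_l\uparrow1$ on $X^\circ$ with $\|d\chi_l\|_{L^2}\to0$. Then $\int\chi_l\,\Delta G\to0$, so the positive measure $\Delta G$ vanishes. A square integrable harmonic form extends across the punctures, which gives the last claim. $\Box$

In the applications below, $|dG|$ is bounded by a multiple of the sum of the absolute values of the sheets, so $dG$ is square integrable.

**Lemma 5.** *If a representation over $K$ has a split family, then its semisimplification has one with the same sheets.*

**Proof.** Let $v_1,\dots,v_m$ be a basis of an invariant subspace. On a disc where (3) holds,
$$G(z)=\log\|v_1\wedge\dots\wedge v_m\|_z=\max_I\Big(\log|\Delta_I|+\sum_{a\in I}\varphi_a(z)\Big),$$
where the $\Delta_I$ are the minors. By Lemma 4, $G$ is harmonic. So a term $I$ which attains the maximum at one point attains it on the whole disc.

By Cramer's rule the subspace has a basis $e'_a=e_a+\sum_{b\notin I}t_{ab}e_b$, $a\in I$, with $|t_{ab}|e^{\varphi_b}\le e^{\varphi_a}$ on the disc. Replacing $e_a$ by $e'_a$ preserves (3). The induced norms on the subspace and on the quotient are therefore split, and share the sheets between them. Conclude by induction. $\Box$

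**Proposition 1.** *Split families for two representations over $K$ with the same character have the same sheets.*

**Proof.** By Lemma 5 we may assume that the representations coincide. Let $G_m(z)$ be the logarithm of the operator norm of the identity of $\bigwedge^mK^n$, from the second norm to the first. If $t$ is the matrix relating two local bases, then
$$G_m=\max_{I,J}\Big(\log|\det t_{IJ}|+\sum_{a\in I}\varphi_a-\sum_{b\in J}\varphi'_b\Big).$$
This function is subharmonic and invariant, hence constant.

At a fixed point $z$, perform Gaussian elimination on $t$, always taking as pivot the entry of greatest weighted size $|t_{ab}|e^{\varphi_a(z)-\varphi'_b(z)}$. The elementary operations are isometries. So we can order both bases in such a way that, for every $m$, the leading $m\times m$ minor attains $G_m(z)$. Then the harmonic function $\sum_{a\le m}(\varphi_a-\varphi'_a)$ has a local maximum at $z$, and is constant. Taking differences gives $d\varphi_a=d\varphi'_a$ for all $a$. $\Box$

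### 3.2 The periods

**Proposition 2.** *Let $K_0\subset K$ be a subfield containing the traces of $\rho$, and let $\Lambda$ be the $\mathbb Q$-span of $\log|K_0^\times|$. Then the real parts of the periods of $\eta_1,\dots,\eta_n$ belong to $\Lambda$.*

**Proof.** Let $K_1\supset K_0$ be a maximal subfield of $K$ with $\log|K_1^\times|\subset\Lambda$. It is algebraically closed. It is also spherically complete. Otherwise some nested balls of $K_1$ have no common point in $K_1$, but have one, say $c$, in $K$. Then $|c-c'|\in|K_1^\times|$ for all $c'\in K_1$, so $K_1(c)$ contradicts maximality.

By Lemma 5 we may assume that $\rho$ is semisimple, hence defined over $K_1$. We claim that the norms restricted to $K_1^n$ form a split family. We use two facts about finite-dimensional spaces over a spherically complete field [4]. Any two ultrametric norms have a common orthogonal basis. Moreover, $\sum\log\|v_i\|-\log|\det(v_i)|$ attains its minimum exactly at the orthogonal bases.

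On a disc, group together the terms of (3) which have the same sheet. Then $\|\cdot\|_z=N_{\varphi(z)}$, where
$$\log N_w(v)=\max_a\,(c_a(v)+w_a),$$
the map $\varphi=(\varphi_a)$ is harmonic, and no difference $\varphi_a-\varphi_b$ with $a\neq b$ is constant. Put
$$F(w)=\min\Big(\sum\log N_w(v_i)-\log|\det(v_i)|\Big),$$
the minimum being taken over the bases of $K_1^n$. This function is Lipschitz. It is convex, as one sees by using a common orthogonal basis for the two ends of a segment.

The functions $F\circ\varphi$ patch together, and Lemma 4 shows that they are harmonic. If $l\le F$ is an affine function touching $F$ at a point $w_0=\varphi(z_0)$, the maximum principle gives $F\circ\varphi=l\circ\varphi$. So $F$ is affine on the convex hull of the image of $\varphi$. Again by the maximum principle, $w_0$ lies in the relative interior of this hull.

Choose a segment $[w_0-\xi,w_0+\xi]$ in the hull such that the coordinates of $\xi$ are distinct. Let $(v_i)$ be a common orthogonal basis for its ends. Since $F$ is affine on the segment, this basis is minimizing along it, and each convex function $\log N_w(v_i)$ is affine there. As the slopes $\xi_a$ are distinct, a single index attains the maximum defining $\log N_{w_0}(v_i)$.

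Hence $\sum\log N_w(v_i)-\log|\det(v_i)|$ is affine in a full neighbourhood of $w_0$. It lies above the convex function $F$ and touches it at $w_0$, so the two agree near $w_0$. The basis $(v_i)$ is therefore orthogonal near $z_0$, and each $\log\|v_i\|_z$ is one of the $\varphi_a$ plus a constant. This proves the claim.

Extend scalars back to $K$. By Proposition 1 the new family has the sheets $\eta_1,\dots,\eta_n$. By (4), applied over $K_1$, its $n$ harmonic germs are well defined modulo $\Lambda$, and are permuted by continuation along loops in $X^\circ$. Continuation along a loop $\sigma$ of $Y$ adds $\operatorname{Re}\int_\sigma\eta_i$ to a germ with sheet $\eta_i$. A positive multiple of this number must then lie in $\Lambda$. $\Box$

## 4 The monodromy at infinity

Let $x$ be a finite collection of traces which embeds $M_B$ in an affine space. We regard $x$ as a holomorphic map on $Z$ and on $S\setminus S_0$. On compact subsets of $S$, Grönwall's lemma gives
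$$\log^+\|x\|\le C/|\hbar| . \tag{5}$$
The equivalence of (a) and (b) will follow from Proposition 2 and the next statement.

**Proposition 3.** *Let $k\ge1$. There are smooth points $p_j\in Z$, positive numbers $\hbar_j\to0$ and a constant $C$ with the following property. For each $d\geq 1$, and all $j$ large enough in terms of $d$, every polynomial in $x$ of degree at most $d$ which is not identically zero on $Z$ vanishes at $p_j$ to order at most*
$$C\,d\,\hbar_j^{\,k-2b}.$$

The proof takes four lemmas. Constants denoted by $C$ depend neither on $\tau$ nor on $d$.

Each period in Lemma 2 may be taken along a simple loop of $Y$ lying over $X^\circ$. Shrink $B$ so that fixed loops of $X$ serve for all its points, and multiply each period by the multiplicity of its eigenform. Number the periods so that $\Pi_1,\dots,\Pi_b$ are holomorphic coordinates on $B$.

**Lemma 6.** *Near each point of $h^{-1}(B)\subset S_0$ there are holomorphic functions $V_1,\dots,V_{2b}$ on $S$, equal to $\Pi_\sigma\circ h$ on $S_0$, such that:*

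*(i) two local choices of $V_\sigma$ differ by $2\pi i\,m\hbar+\hbar^2f$, with $m\in\mathbb Z$ and $f$ holomorphic;*

*(ii) $V_\sigma=\Phi_\sigma(V_1,\dots,V_b,\tau)+\hbar f_\sigma$, with $\Phi_\sigma$ and $f_\sigma$ holomorphic.*

**Proof.** Thicken the loop of $\Pi_\sigma$ to an annulus, and pull the family back to the product of this annulus with a small ball of $S$. Vector bundles on this product are trivial. The eigenvalues of $A$ close to the chosen eigenform are separated from the others, which splits the bundle into two summands. In a frame adapted to this splitting, the off-diagonal blocks $A_{12},A_{21}$ of the new matrix are divisible by $\hbar$. Put
$$V_\sigma=\oint\operatorname{tr}A_{11}\,dz .$$

Two adapted frames are related by $g\tilde A=Ag-\hbar g'$. The diagonal blocks have disjoint spectra, so $g_{12}$ and $g_{21}$ are divisible by $\hbar$. Hence
$$\tilde A_{11}\equiv g_{11}^{-1}A_{11}g_{11}-\hbar\,g_{11}^{-1}g_{11}'\pmod{\hbar^2}.$$
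Taking traces and integrating gives (i).

By (i), each $V_\sigma$ is a global section of $\mathcal O_S/(\tau^N)$ over $h^{-1}(B)$. On a connected component, Lemma 2(i) shows that any such section agrees modulo $\tau$ with a holomorphic function of $V_1,\dots,V_b$. Subtract this function, divide by $\tau$, and repeat. After $N$ steps we obtain (ii). $\Box$

Let $B_2\Subset B_1\Subset B$ be balls around a point $a_0$. Choose a relatively compact open set $T\subset S$ with
$$h^{-1}(\bar B_2)\subset T,\qquad \bar T\cap S_0\subset h^{-1}(B_1).$$
Choose $r,\theta_0>0$ such that
$$|\operatorname{Re}(e^{-i\theta}\Pi(a))-\operatorname{Re}\Pi(a_0)|>4r\quad\text{for }|\theta|\le\theta_0,\ a\in\bar B_1\setminus B_2 .$$
Call $\tau\neq0$ *admissible* if it is sufficiently small and $|\arg\hbar|\le\theta_0$. Write $T_\tau=T\cap S_\tau$.

Cover $\bar T\cap S_0$ by finitely many charts carrying functions $V^\alpha=(V^\alpha_\sigma)$ as in Lemma 6, and take a partition of unity $\chi_\alpha$. On $T_\tau$ define
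$$W=\sum_\alpha\chi_\alpha\operatorname{Re}\Big(\frac{|\hbar|}{\hbar}V^\alpha\Big)-\operatorname{Re}\Pi(a_0)\ \in\mathbb R^{2b}.$$
For admissible $\tau$, the set $\{|W|\le3r\}$ is compact in $T_\tau$. If $b=0$, then $S_0$ is compact and everything below holds with $W=0$. Fix a Kähler form $\omega$ on $S$.

**Lemma 7.** *Let $\tau$ be admissible. Let $P$ be holomorphic on $T_\tau$ with $\log|P|$ integrable, and let $\psi$ be smooth and plurisubharmonic. Then*
$$\int_{|W|<r}dd^c\log|P|\wedge(dd^c\psi)^{k-1}\le C\,|\hbar|^{2(k-b)}\,(\sup|\psi|)^{k-1}\int_{T_\tau}\big|\log|P|\big|\,\omega^k .$$

**Proof.** The terms $2\pi i\,m\hbar$ of Lemma 6(i) do not contribute to $W$. So in each chart $W$ differs from the pluriharmonic map $\operatorname{Re}(|\hbar|V^\alpha/\hbar)-\operatorname{Re}\Pi(a_0)$ by the restriction of a function on $S$ of $C^2$ norm $O(|\hbar|^2)$. In particular $\pm dd^cW_\sigma\le C|\hbar|^2\omega$. For a large constant $C_0$, the closed form
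$$\beta=dd^c|W|^2+C_0|\hbar|^2\omega$$
therefore satisfies $\beta\ge\sum dW_\sigma\wedge d^cW_\sigma+|\hbar|^2\omega$. It follows that for each fixed smooth function $\chi$ on $\mathbb R^{2b}$,
$$\pm\,dd^c\chi(W)\le C\beta . \tag{6}$$

By Lemma 6(ii), on $S_\tau$ each $dV_\sigma$ is a bounded combination of $dV_1,\dots,dV_b$, up to $O(|\hbar|)$. Hence
$$\beta\le C\Big(\sum_{\sigma\le b}i\,dV_\sigma\wedge d\bar V_\sigma+|\hbar|^2\omega\Big).$$
The sum is a bounded form of rank at most $b$, so
$$\beta^k\le C|\hbar|^{2(k-b)}\omega^k. \tag{7}$$

Choose $k$ cut-off functions of $W$, supported in $\{|W|<2r\}$. Take the first equal to $1$ on $\{|W|\le r\}$, and each of the others equal to $1$ on the support of the preceding one. For such a function $\chi$ and a closed positive current $\Theta$ of bidimension $(1,1)$, (6) gives
$$\int\chi\,dd^c\psi\wedge\Theta=\int\psi\,dd^c\chi\wedge\Theta\le C\sup|\psi|\int_{\operatorname{supp}\chi}\beta\wedge\Theta .$$
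Use this $k-1$ times to replace each factor $dd^c\psi$ by $\beta$. A last integration by parts gives
$$\int\chi\,dd^c\log|P|\wedge\beta^{k-1}\le C\int\big|\log|P|\big|\,\beta^k ,$$
and (7) completes the proof. $\Box$

**Lemma 8.** *There is $L>0$ such that, for all sufficiently small admissible $\tau$ and all $s,s'\in T_\tau$,*
$$\|x(s)-x(s')\|\le e^{-L/|\hbar|}\quad\Longrightarrow\quad|W(s)-W(s')|<r/2 .$$

**Proof.** Otherwise take counterexamples $s_j,s'_j$ with $L=j$ and $\tau_j\to0$. We may assume that both sequences and $\arg\hbar(s_j)$ converge. The two representations over $K$ of section 3 then have the same character. By Lemma 3 and Proposition 1, the two limits have the same image under $h$. Thus $W(s_j)-W(s'_j)\to0$, a contradiction. $\Box$

Let $\mathcal P_d$ be the space of restrictions to $Z$ of the polynomials in $x$ of degree at most $d$, equipped with any norm.

**Lemma 9.** *Fix $\delta_0\in(0,1/2)$. Let $P_j\in\mathcal P_d$ have norm one, and let $t_j\to0$ be positive. For large $j$ there is $\tau$ with $|\tau/t_j-1|\le\delta_0$ and*
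$$\int_{T_\tau}\big|\log|P_j|\big|\,\omega^k\le C\,d/|\hbar| .$$

**Proof.** Cover $\bar T\cap S_0$ by finitely many unit polydiscs, with coordinates valid in larger polydiscs, in which $\tau=z_1\cdots z_l$. For $u\in\mathbb R^l$, let $m_j(u)$ be the mean of $\log|P_j|$ over the set
$$\{\log|z_i|=u_i\ \text{ for } i\le l,\quad |z_i|<1\ \text{ for } i>l\}.$$
This is a convex function of $u$. The unit sphere of $\mathcal P_d$ is compact, and none of its elements vanishes identically on a polydisc. So the $m_j$ are locally uniformly bounded. By convexity, for $u_1,\dots,u_l\le0$,
$$m_j(u)\ge-C_d\Big(1+\sum|u_i|\Big)=-C_d\big(1+\log(1/|\tau|)\big).$$
By (5), $\log^+|P_j|\le Cd/|\hbar|+C_d$. Hence, for small $\tau$, the mean of $\big|\log|P_j|\big|$ over each of these sets is at most $Cd/|\hbar|$.

The measure $\omega^k\wedge i\,d\tau\wedge d\bar\tau$ is at most $C|\nabla\tau|^2$ times Lebesgue measure. The density $|\nabla\tau|^2$ depends only on $|z_1|,\dots,|z_l|$. Its integral over $\{|\tau|\le2t_j\}$ is $O(t_j^2)$, as one sees by integrating the term $|\partial\tau/\partial z_i|^2$ first in $z_i$. Therefore
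$$\int_{T\cap\{t_j/2\le|\tau|\le2t_j\}}\big|\log|P_j|\big|\,\omega^k\wedge i\,d\tau\wedge d\bar\tau\le C\,d\,t_j^{2-N}.$$
Fubini's theorem on the disc $|\tau-t_j|\le\delta_0t_j$ gives the required $\tau$. $\Box$

**Proof of Proposition 3.** Take a holomorphic arc in $S$ through a point of $h^{-1}(a_0)$, lying neither in $S_0$ nor over the singular locus of $Z$. On it choose points tending to $S_0$ at which $\tau=t_j>0$. Let $p_j\in Z$ be the corresponding smooth points, and put $\hbar_j=t_j^N$. Then $\hbar_j\cdot p_j$ converges to a point $q\in Z_0$ with $h(q)=a_0$.

If $|\tau/t_j-1|\le\delta_0$, then $\hbar\cdot p_j=\zeta\cdot(\hbar_j\cdot p_j)$ with $\zeta=(\tau/t_j)^N$ close to $1$. The map $S\to\hat Z$ is proper. So we can fix $\delta_0$ so small that, for large $j$, every such $\tau$ is admissible, and all the points of $S_\tau$ above $p_j$ lie in $T_\tau\cap\{|W|<r/2\}$.

Let $P_j\in\mathcal P_d$, of norm one, vanish at $p_j$ to the greatest possible order $\mu_j$. Choose $\tau$ by Lemma 9, and put
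$$\delta=e^{-L/|\hbar|},\qquad\psi=\log\big(\delta^2+\|x-x(p_j)\|^2\big).$$
By (5), $|\psi|\le C/|\hbar|$ on $T_\tau$.

By Lemma 8, the set $\Omega=\{s\in T_\tau:\|x(s)-x(p_j)\|<\delta\}$ lies in $\{|W|<r\}$. Hence $x$ maps $\Omega$ properly into the ball of radius $\delta$ around $x(p_j)$. The direct image of the divisor of $P_j$ is an effective analytic cycle of dimension $k-1$ in this ball.

The map $S_\tau\to Z$ is proper and onto, and $\Omega$ contains the whole preimage of a neighbourhood of $p_j$. So near the centre this cycle is at least the divisor of $P_j$ on $Z$, and its multiplicity there is at least $\mu_j$. On the ball we have $dd^c\psi\ge dd^c\|x\|^2/(4\delta^2)$. Lelong's lower bound for the volume of an analytic cycle now gives
$$\mu_j\le C\int_\Omega dd^c\log|P_j|\wedge(dd^c\psi)^{k-1}.$$
By Lemmas 7 and 9,
$$\mu_j\le C\,|\hbar|^{2(k-b)}\,|\hbar|^{1-k}\,d\,|\hbar|^{-1}=C\,d\,|\hbar|^{k-2b}.$$
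Finally, $|\hbar|$ is comparable with $\hbar_j$. $\Box$

**Proof of Theorem 1, (a)$\Leftrightarrow$(b).** The case $k=0$ is trivial, so let $k\geq 1$. Let $\ell$ be the dimension of the Zariski closure of $RH(Z)$. Since $RH(Z)$ is a closed irreducible analytic set of dimension $k$, condition (a) means that $\ell=k$.

We first show that $2b\le\ell$. By Lemma 2 there is $a\in B$ at which the $2b$ numbers $\operatorname{Re}\Pi_\sigma(a)$ are linearly independent over $\mathbb Q$. Take a sequence in $S$, with $\tau>0$, tending to a point of $h^{-1}(a)$. The field $K_0=\mathbb C(x)\subset K$ has transcendence degree at most $\ell$ over $\mathbb C$. Elements with multiplicatively independent absolute values are algebraically independent over $\mathbb C$, so $\dim_{\mathbb Q}\Lambda\le\ell$. Proposition 2 gives $2b\le\ell$.

Next, $k\le2b$. Indeed, some non-zero element of $\mathcal P_1$ vanishes at $p_j$, while for $2b<k$ the bound of Proposition 3 tends to zero. Thus
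$$k\le2b\le\ell,$$
and (a) implies (b).

Conversely, let $2b=k$. By Proposition 3, for each $d$ and large $j$, the space $\mathcal P_d$ injects into the space of jets of order $\lfloor Cd\rfloor$ at $p_j$. Hence $\dim\mathcal P_d\le(Cd+1)^k$. But $\dim\mathcal P_d$ grows like $d^{\,\ell}$, so $\ell=k$. $\Box$

## 5 Reduction modulo $p$

The space $\mathcal M$ exists over $\mathcal A$. Its fibres are the moduli spaces of the reduced data, up to finite universal homeomorphisms, which do not affect the dimensions below. In characteristic $p$, let $h_p$ be the characteristic polynomial of the $p$-curvature
$$v\mapsto\nabla_v^{\,p}-\hbar^{p-1}\nabla_{v^p}.$$
We use the theorem that *the map $(h_p,\hbar)$ from $\mathcal M$ to affine space is proper, also for a family of curves* [9, 18]. For $\hbar=0$ the $p$-curvature is the $p$-th power of the Higgs field. There $h_p$ is the composition of $h$ with a finite map.

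**End of the proof of Theorem 1.** For almost all reductions, $Z$ and $\hat Z$ remain irreducible, $\hat Z$ remains the closure of the orbit of $Z$, and $h(Z_0)$ keeps the dimension $b$. Fix such a reduction.

By properness, the image $I$ of $\hat Z$ under $(h_p,\hbar)$ is closed. It is irreducible and $\hbar$ is not constant on it, so all the non-empty fibres of $\hbar$ on $I$ have dimension $\dim I-1$. The fibre over $1$ is $h_p(Z)$. The fibre over $0$ is $h_p(Z_0)$, which has dimension $b$. Hence $\dim h_p(Z)=b$.

Moreover $h_p$ maps $Z$ properly onto the affine variety $h_p(Z)$. The ring of regular functions on $Z$ is thus finite over that of $h_p(Z)$, and has Krull dimension $b$. So the dimensions in (b), (c) and (d) all equal $b$, and we have seen that $2b\ge k$. $\Box$

**Proof of Theorem 2.** Condition (b) is invariant under automorphisms of $\mathbb C$, which proves (i).

For (ii) we may assume that the base is a smooth irreducible curve. The total space of the family is then irreducible, and $\dim Z_t$ is constant. Given two points $t_1,t_2$, define them and the family over $\mathcal A$, and take a general reduction. The image of the total space under the proper map $(h_p,t)$ is closed and irreducible. Its fibres over $t_1$ and $t_2$ are non-empty, so they have the same dimension. By (c), $Z_{t_1}$ is bi-algebraic if and only if $Z_{t_2}$ is.

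For (iii), the graph of $f$ is a subvariety of $M_{dR}\times M'_{dR}$, which is the moduli space attached to the disjoint union of the two curves. This graph is isomorphic to $Z$, so it satisfies (d) and is bi-algebraic. Thus $RH\circ f\circ RH^{-1}$ is a holomorphic map with algebraic graph, and such a map is regular [24, Proposition 8]. $\Box$
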